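\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{question*}{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\dist}{\operatorname{dist}}

\title{Smooth area-preserving twist maps with bounded orbits\\ and no periodic orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

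\begin{document}
\maketitle

\begin{abstract}
\noindent We show that a bounded orbit of a smooth area-preserving twist map does not force a periodic orbit. For every irrational $\omega$ of constant type, we construct $(a)$ a $C^\infty$ area-preserving twist map of the cylinder whose bounded orbits form exactly one Aubry--Mather Cantor set, of rotation number $\omega$; $(b)$ a $C^\infty$ exact standard-like map with a locally maximal Aubry--Mather Cantor set, which is therefore not a limit of periodic orbits. We deduce that the depinning force of a smooth generalized Frenkel--Kontorova chain can have a strict global maximum at an irrational mean spacing.
\end{abstract}

\section{Introduction}

Periodic orbits of area-preserving twist maps have been studied since Poincar\'e and Birkhoff \cite{B13}. Their quasi-periodic counterparts were found by Aubry and Le Daeron \cite{AL} and by Mather \cite{Ma}, and Katok \cite{K82} obtained them as limits of periodic orbits. See \cite{Ban} for an account of this theory.

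Let $\T=\R/\Z$. By a \emph{twist map} we mean a $C^\infty$ diffeomorphism $F\colon(x,y)\mapsto(x',y')$ of $\T\times\R$, isotopic to the identity, which preserves $dx\wedge dy$ and satisfies $\inf\partial x'/\partial y>0$. Its \emph{flux} is the signed area between an essential circle and its image, and $F$ is \emph{exact} if the flux is zero. An \emph{Aubry--Mather set} is a compact invariant set which projects injectively to $\T$ and on which a lift of $F$ preserves the order of the first coordinates. We do not ask that it minimize the action. An orbit is \emph{bounded} if it is bounded in both time directions.

An exact twist map has periodic orbits of all rational rotation numbers. When the flux is not zero, every orbit may drift to infinity. This paper concerns the situation in between.

\begin{question*}
Does a smooth area-preserving twist map with a bounded orbit have a periodic orbit?
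\end{question*}

The answer is positive in the familiar cases. If there is an essential invariant circle, then the map is exact. If a compactly supported invariant measure has non-zero Lyapunov exponents, then Katok's closing lemma \cite{K80} applies. For a \emph{standard-like} map
\begin{equation}\label{standard}
G_\varphi(x,y)=\bigl(x+y+\varphi(x),\,y+\varphi(x)\bigr),
\end{equation}
the averages of $\varphi$ along a bounded orbit tend to zero. Hence $\varphi$ vanishes somewhere, and $G_\varphi$ has a fixed point.

Without the twist condition, trapping an orbit without creating a periodic one is the main step in the counterexamples to the Seifert conjecture. Schweitzer \cite{Sch} achieved it by adding to a Denjoy flow \cite{Den} a one-way drift which vanishes only on the minimal set. G.~Kuperberg \cite{Kup} found a volume-preserving version of class $C^1$, and Ginzburg and G\"urel \cite{GG} a Hamiltonian version of class $C^2$. A $C^\infty$ counterexample to the Hamiltonian Seifert conjecture in dimension four, built on an aperiodic diffeomorphism, appeared recently in \cite{HS}. The twist condition is the discrete form of convexity of the Hamiltonian in the momentum \cite{Mo}, so the Question asks whether such a smooth trap is compatible with convexity. To our knowledge these works leave it open, although we know of no printed formulation in exactly this form.

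For twist maps, the closest results concern invariant circles with Denjoy dynamics. Herman \cite{H83} constructed them in class $C^{3-\varepsilon}$, and L.~Wang \cite{W1,W2} in class $C^\infty$. Those maps are exact, and so they have periodic orbits of every rational rotation number.

Our main result, proved in Section \ref{MAP}, answers the Question in the negative. Recall that an irrational number is of \emph{constant type} if its partial quotients are bounded, as they are for the golden mean.

\begin{theorem*}
Let $\omega\in(0,1)$ be of constant type. There exist a $C^\infty$ area-preserving twist map $F$ and a minimal Aubry--Mather Cantor set $\mathcal M$ of rotation number $\omega$ such that $\mathcal M$ is the union of all the bounded orbits of $F$. In particular, $F$ has no periodic point.
\end{theorem*}

The full statement is Theorem \ref{main}. It has the following two consequences, which are Corollaries \ref{exact} and \ref{FK}.

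\begin{corollary*}
Let $\omega\in(0,1)$ be of constant type.
\begin{itemize}
\item[$(a)$] Some $C^\infty$ exact standard-like map has a locally maximal Aubry--Mather Cantor set of rotation number $\omega$. This set is not a Hausdorff limit of periodic orbits.
\item[$(b)$] For some $C^\infty$ generalized Frenkel--Kontorova chain, the depinning force has a strict global maximum at the mean spacing $\omega$.
\end{itemize}
\end{corollary*}

Section \ref{CANTOR} constructs a Cantor set $\Lambda\subset\T$ with a Denjoy map $g$, and a smooth function $\varphi_0$ equal to $g+g^{-1}-2\,\mathrm{id}$ on $\Lambda$. This way of producing twist maps is due to Herman \cite{H83}. The lengths of the gaps follow positive solutions of Jacobi equations which oscillate widely between return times. The use of such solutions to reach $C^\infty$ regularity appears in \cite{W2}. Here they are arranged so that, on each member $H_n$ of a nested sequence of sets, a force of size $1/R_n$ has an effect of order one on the return dynamics. The numbers $R_n$ grow faster than every power of the inverse length scales of step $n$.

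In Section \ref{SHADOW} we add, as Schweitzer did, a non-negative force vanishing on $\Lambda$. Twist creates a difficulty at this point. A small vertical displacement makes an orbit slide along the Cantor set, and it might close up by jumping over the gaps where the added force acts. We show that a sliding orbit has almost constant velocity during many returns to $H_n$. Since $\Lambda$ is uniformly porous, such an orbit must land in a gap, and there the added force, multiplied by $R_n$, expels it. An induction on $n$ then isolates the Cantor set. In Section \ref{MAP}, a drift depending on the velocity removes the remaining bounded orbits.

\section{Preliminaries}

We collect here some facts on generating functions, on rotations of constant type and on second order difference equations. For a sequence $(w_i)$ we write $\Delta w_i=w_{i+1}-2w_i+w_{i-1}$.

The number $\omega$ is fixed throughout. The construction depends on three integers $m$, $L_*$ and $M$. They are chosen in this order, each large enough in terms of $\omega$ and of the preceding ones. \emph{The constants $C,C_1,C_2,\dots$ and $c_0$ depend only on $\omega$}, and $C$ may change from line to line.

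\subsection{Generating functions}

Let $h\in C^\infty(\R^2)$ satisfy $\frac12\le-\partial_{12}h\le2$, and suppose that $h(x+1,x'+1)-h(x,x')$ is constant. The maps $x'\mapsto\partial_1h(x,x')$ and $x\mapsto\partial_2h(x,x')$ are diffeomorphisms of $\R$. Therefore the relations
\begin{equation}\label{generating}
y=-\partial_1h(x,x'),\qquad y'=\partial_2h(x,x')
\end{equation}
define a diffeomorphism of $\R^2$. It satisfies $y'dx'-y\,dx=dh$, and it lifts a twist map whose flux is the above constant. We use the same letter for the map and its lift.

\subsection{The rotation cut along an orbit}

Let $\|t\|$ be the distance from $t$ to $\Z$. By a \emph{denominator} we mean the denominator of a convergent of $\omega$. Since $\omega$ is of constant type, there is an integer $\kappa\ge2$ with the following standard properties.
\begin{itemize}
\item[(R1)] $\|k\omega\|\ge1/(\kappa|k|)$ for every integer $k\ne0$.
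\item[(R2)] Any $N$ consecutive points of an orbit of the rotation by $\omega$ cut $\T$ into arcs of length at most $\kappa/N$.
\item[(R3)] For every $t\ge1$, the interval $[t,\kappa t]$ contains a denominator.
\end{itemize}
We set $A=\kappa^2$.

Let $X$ be the cyclically ordered Cantor set obtained from $\T$ by replacing each point $j\omega$, $j\in\Z$, with two adjacent points $j^-<j^+$. The rotation induces a minimal homeomorphism $\tau$ of $X$, with $\tau(j^\pm)=(j+1)^\pm$. Cutting $X$ between $j^-$ and $j^+$ for all $|j|\le N$ gives $2N+1$ clopen arcs, which we call the \emph{$N$-cells}. If $|j|>N$, then $j^-$ and $j^+$ lie in the same $N$-cell.

\subsection{Weights, clocks and profiles}

\begin{definition}
Let $H\subset X$ be clopen and non-empty, and let $R\ge1$. A \emph{weight} for $(H,R)$ is a continuous function $\xi\colon X\to(0,\infty)$, equal to $1$ on $H$, such that
\begin{equation}\label{resistance}
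\sum_{i=0}^{r-1}\frac1{\xi(\tau^i\theta)\,\xi(\tau^{i+1}\theta)}=R
\end{equation}
whenever $\theta\in H$ has first return time $r$ to $H$. Its \emph{potential} is
$V=(\xi\circ\tau-2\xi+\xi\circ\tau^{-1})/\xi$.
\end{definition}

Fix a weight and a point $\theta\in X$, and write $\theta_i=\tau^i\theta$. We call $i$ a \emph{visit} if $\theta_i\in H$. The \emph{clock} along $\theta$ is the increasing sequence $(\sigma_i)$ defined by
\[
\sigma_{i+1}-\sigma_i=\frac1{R\,\xi(\theta_i)\,\xi(\theta_{i+1})}.
\]
By \eqref{resistance}, we can normalize it so that the visits correspond exactly to the integers. The \emph{profile} of a sequence $(w_i)$ along $\theta$ is the function $u$ which is affine on each $[\sigma_i,\sigma_{i+1}]$ and satisfies $u(\sigma_i)=w_i/\xi(\theta_i)$. We write $[u'](t)=u'(t+)-u'(t-)$ for the jump of its slope. The next lemma is the classical ground state substitution.

\begin{lemma}\label{jump}
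One has $[u'](\sigma_i)=R\,\xi(\theta_i)\bigl(\Delta w_i-V(\theta_i)w_i\bigr)$.
\end{lemma}

\begin{proof}
The slope on $[\sigma_i,\sigma_{i+1}]$ is $R\bigl(\xi(\theta_i)w_{i+1}-\xi(\theta_{i+1})w_i\bigr)$. Subtract the same expression at $i-1$.
\end{proof}

\begin{lemma}\label{slopes}
Let $u$ be continuous and piecewise affine on $[t-m,t+m]$.
\begin{itemize}
\item[$(a)$] Suppose that $|u|\le\rho$, that $[u']\ge-\rho/m^2$ at the integers, and that $[u']\ge0$ elsewhere. Then $|u'(t\pm)|\le4\rho/m$.
\item[$(b)$] Suppose that $t\in\Z$, that $u>0$, that $|[u']|\le u/m^2$ at the integers, and that $[u']=0$ elsewhere. Then $|u(t\pm1)-u(t)|\le3u(t)/m$.
\end{itemize}
\end{lemma}

\begin{proof}
$(a)$ The interval $[t,t+m]$ contains at most $2m$ integers. If one of the slopes $u'(t\pm)$ exceeded $4\rho/m$, then $u'>2\rho/m$ on $(t,t+m)$, which contradicts $|u|\le\rho$. A slope below $-4\rho/m$ is excluded in the same way on $(t-m,t)$.

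$(b)$ Suppose that $u(t+1)-u(t)<-2u(t)/m$. As long as $u\le u(t)$, the slope increases by at most $u(t)/m^2$ at each integer. By induction it stays below $-u(t)/m$ on $(t,t+m)$, and so $u(t+m)<0$, which is impossible. Together with the symmetric argument, this gives $u(t\pm1)-u(t)\ge-2u(t)/m$. The sum of these two differences is at most $u(t)/m^2$, which yields the upper bounds.
\end{proof}

\section{A porous Denjoy set with a smooth force}\label{CANTOR}

In this section we construct a sequence of weights, use them to define the gaps of a Cantor set, and show that the corresponding force extends smoothly to the circle.

\subsection{A sequence of weights}

Set $\mu=m^{-2}$ and $Q_0=1$. By (R3) we can choose denominators $Q_1,Q_2,\dots$ such that
\[
L_n:=Q_{n+1}/Q_n\in[L_*+n,\ \kappa(L_*+n)].
\]
Define
\[
D_n=\mu L_n/A^2,\qquad R_0=1,\qquad R_{n+1}=e^{D_n}R_n .
\]
We take $L_*$ so large that $D_n\ge4$ and $e^{D_n}\ge A^2L_n$ for all $n$. In particular, $L_n\ge4A^2$ and $\sum_{k\ge n}1/R_k\le2/R_n$.

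Let $H_0=X$. For $n\ge1$, let $H_n$ be the clopen arc which contains $0^\pm$ and ends at the cuts $\pm Q_n\omega$. These sets decrease. The arc $H_n$ has length $2\|Q_n\omega\|\in[2/(\kappa Q_n),2/Q_n]$, so (R1) and (R2) give
\begin{equation}\label{returns}
\text{every first return time to $H_n$ lies in }[Q_n/A,\ AQ_n].
\end{equation}
This also holds for $n=0$.

\begin{proposition}\label{weights}
There are weights $\xi_n$ for $(H_n,R_n)$, with potentials $V_n$, such that $\xi_0=1$ and the following hold for all $n\ge0$.
\begin{itemize}
\item[$(a)$] $e^{-D_n}\xi_n\le\xi_{n+1}\le\xi_n$.
\item[$(b)$] $V_{n+1}=V_n$ outside $H_n$, and $|V_{n+1}-V_n|\le C\mu^2/R_n$ on $H_n$.
\item[$(c)$] The functions $\xi_n$, $V_n$ and $\mathbf 1_{H_n}$ are constant on the $2AQ_n$-cells.
\item[$(d)$] If $\theta\in H_{n+1}$, and $\theta'$ is the next or the previous point of its orbit in $H_n$, then $|\xi_{n+1}(\theta')-1|\le C\mu^2$.
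\end{itemize}
\end{proposition}

Clocks and profiles taken with respect to $\xi_n$ will be said to be of \emph{level $n$}.

\begin{proof}
Suppose that $\xi_n$ is given. We prescribe the level $n$ profile $\eta$ of $\xi_{n+1}$ along each orbit. Consider two consecutive visits to $H_{n+1}$, at level $n$ clock times $s$ and $s+L$. By \eqref{returns}, the integer $L$ lies in $[L_n/A^2,A^2L_n]$. For $D\in[0,D_n]$ put
\[
\eta(s+k)=\exp\bigl(-D\sin^2(\pi k/L)\bigr),\qquad k=0,\dots,L,
\]
and let $\eta$ be affine between consecutive integers.

A positive affine function satisfies $\int_a^b\eta^{-2}=(b-a)/(\eta(a)\eta(b))$. Hence the sum \eqref{resistance} for $\xi_{n+1}$, taken over this return, equals
\[
R_n\int_s^{s+L}\frac{d\sigma}{\eta(\sigma)^2}=R_n\sum_{k=0}^{L-1}\frac1{\eta(s+k)\,\eta(s+k+1)} .
\]
The last sum is continuous and strictly increasing in $D$. For $D=0$ it equals $L\le e^{D_n}$. For $D=D_n$ its term of index $\lfloor L/2\rfloor$ is at least $e^{D_n}$, because $L\ge4$. We choose the unique $D=D(n,L)$ for which the sum is $e^{D_n}$. Then $\xi_{n+1}=1$ on $H_{n+1}$, the identity \eqref{resistance} holds with $R_{n+1}$, and $(a)$ is clear.

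We have $D/L\le\mu$ and $1/L\le\mu$. So $E(t)=\exp(-D\sin^2(\pi t/L))$ satisfies $|E'|\le\pi\mu E$ and $|E''|\le3\pi^2\mu^2E$. Moreover $E=1$ and $E'=0$ at $0$ and at $L$, so the functions belonging to successive returns fit together into a $C^1$ function. It follows that $|[\eta']|\le C\mu^2\eta$ at every integer, and that $(d)$ holds. By Lemma \ref{jump},
\[
[\eta']=R_n\,\xi_n\,\xi_{n+1}\,(V_{n+1}-V_n)
\]
at every point of the orbit. On $H_n$ we have $\xi_n=1$ and $\xi_{n+1}=\eta$, while $[\eta']=0$ outside $H_n$. This proves $(b)$.

Finally, $\xi_{n+1}(\theta)$ is determined by the values of $\xi_n$, $\mathbf 1_{H_n}$ and $\mathbf 1_{H_{n+1}}$ at the points $\tau^i\theta$ with $|i|\le AQ_{n+1}$. Since $(A+1)Q_n\le Q_{n+1}$, induction shows that $\xi_n$ is constant on the $(A+1)Q_n$-cells. This gives continuity and $(c)$.
\end{proof}

\subsection{The gaps}

For $n\ge1$, choose a denominator $N_n\in[M^4Q_{n+1},\kappa M^4Q_{n+1}]$. Then $N_{n+1}\ge2N_n$ and $N_n\ge2AQ_{n+1}$, and the points $\pm N_n\omega$ are interior to the arc $H_n$. Once $m$, $L_*$ and $M$ are fixed, we have
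\begin{equation}\label{growth}
\log R_n\ge\frac{\mu}{A^2}\,\frac{n(n-1)}2,\qquad L_n=O(n),\qquad\log N_n=O(n\log n)\qquad(n\to\infty).
\end{equation}

The \emph{generation} $n(j)$ of an integer $j$ is $0$ if $|j|\le N_1$, and it is $n\ge1$ if $N_n<|j|\le N_{n+1}$. For $n=n(j)$, each of the functions $\xi_n$, $V_n$ and $\mathbf 1_{H_n}$ takes the same value at $j^-$ and at $j^+$. We write $\xi_n(j)$ and $V_n(j)$ for the values at $j^+$. We say that $j$ is \emph{active} if $j^\pm\in H_{n(j)}$. All integers of generation $0$ are active, and so are the integers $\pm N_n$.

Let
\[
\lambda(t)=\frac{cM}{M^2+t^2},
\]
where the constant $c>0$ is fixed below. Set $\ell_j=\lambda(j)$ for $|j|\le N_1$. For $n\ge1$, on each of the two ranges $N_n\le\pm j\le N_{n+1}$, define $(\ell_j)$ through its level $n$ profile along $0^+$. This profile equals $\lambda(j)$ at each visit $j$ to $H_n$, and it is affine between consecutive visits. The definitions agree at $j=\pm N_n$, and $\ell_j=\lambda(j)$ for every active $j$.

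\begin{lemma}\label{gaps}
Let $j$ be of generation $n$.
\begin{itemize}
\item[$(a)$] $\frac12\lambda(j)\xi_n(j)\le\ell_j\le2\lambda(j)\xi_n(j)$.
\item[$(b)$] If $j$ is not active, then $\Delta\ell_j=V_n(j)\ell_j$.
\item[$(c)$] If $j$ is active, then $|\Delta\ell_j-V_n(j)\ell_j|\le C\mu^2\ell_j/R_n$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $|\lambda'(t)/\lambda(t)|\le\min(1/M,2/|t|)$. By \eqref{returns}, between two consecutive visits used in the definition, $\log\lambda$ varies by at most $1/M\le\mu^2$. This gives $(a)$. Point $(b)$ is Lemma \ref{jump}.

By the same lemma, $(c)$ follows if both slopes of the level $n$ profile at $j$ have absolute value at most $C\mu^2\ell_j$. This is clear, except on the outer side of $j=\pm N_{n+1}$. In that case, let $j'$ be the first visit to $H_n$ on the outer side. The integers strictly between $j$ and $j'$ are inactive, of generation $n+1$, and $V_{n+1}=V_n$ at them. By $(b)$, the level $n$ profile is affine from $j$ to $j'$, so its slope is $\pm(\ell_{j'}-\ell_j)$. Now $\ell_{j'}/\xi_{n+1}(j')$ is within a factor $e^{1/M}$ of $\ell_j$. We conclude by Proposition \ref{weights}$(d)$.
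\end{proof}

The lengths are proportional to $c$, and $c\le\sum_j\ell_j\le Cc$. We choose $c$ so that $\sum_j\ell_j=1$. Thus $1/C\le c\le1$ and $\ell_0=c/M$.

As in Denjoy's construction, we embed $X$ in $\T$, preserving the cyclic order, so that $j^-$ and $j^+$ bound an open gap $I_j$ of length $\ell_j$. The image is a Cantor set $\Lambda$ of measure zero, which we identify with $X$. Let $\tL\subset\R$ be its lift, and let $g\colon\tL\to\tL$ be the lift of $\tau$ with rotation number $\omega$. Gaps, cells and functions on $\Lambda$ are lifted without change of notation. For $z<z'$ in $\tL$ and $k\in\Z$, we have
\begin{equation}\label{sumgaps}
g^kz'-g^kz=\sum_{I_j\subset[z,z']}\ell_{j+k},
\end{equation}
where the sum runs over the lifted gaps.

\begin{lemma}\label{porous}
Let $z\in\tL$.
\begin{itemize}
\item[$(a)$] For $N\ge1$, the two gaps bounding the $N$-cell of $z$ have length at least $\frac12\lambda(N)\xi_{n(N)}(z)$.
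\item[$(b)$] There is $c_0\in(0,1)$ such that, for every $s\in(0,\ell_0]$, the point $z$ lies in a cell of diameter at most $s$ whose two bounding gaps have length at least $c_0s$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $P$ be the $N$-cell of $z$, and put $w(N)=\lambda(N)\xi_{n(N)}(z)$. A gap $I_j$ bounding $P$ has $|j|\le N$. The function $\xi_{n(j)}$ is constant on $P$, so $\xi_{n(j)}(j)=\xi_{n(j)}(z)\ge\xi_{n(N)}(z)$. Thus $(a)$ follows from Lemma \ref{gaps}$(a)$.

Now let $N\ge M$. A gap $I_j$ with both ends in $P$ has $|j|\ge N+1$. Since $\xi_{n(N+1)}$ is constant on $P$, its length is at most $2\lambda(j)\xi_{n(N+1)}(z)$. By (R1) and (R2), the indices of two such gaps differ by at least $N/A$. Therefore
\[
\operatorname{diam}P\le4\,\xi_{n(N+1)}(z)\sum_{t\ge0}\lambda(N+1+tN/A)\le Cw(N+1).
\]
Here we used that $\lambda(t)$ is within a factor $2$ of $cM/t^2$ for $t\ge M$.

With this value of $C$, take the least $N\ge M$ such that $Cw(N+1)\le s$. If $N>M$, then $w(N)>s/C$. If $N=M$, then $w(N)=\ell_0/2\ge s/2$. In both cases $(b)$ follows from $(a)$.
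\end{proof}

\begin{lemma}\label{small}
On $\tL$ one has $|g-\mathrm{id}-\omega|\le CM^{-3/2}$ and $|g+g^{-1}-2\,\mathrm{id}|\le CM^{-5/2}$.
\end{lemma}

\begin{proof}
Let $S(t)=\frac12-\{t\}$, where $\{t\}$ is the fractional part. Up to an additive constant, the point of $\tL$ corresponding to $\theta\in\R\setminus(\Z+\omega\Z)$ is $\theta+\sum_j\ell_jS(\theta-j\omega)$. Such points are dense. At them, the two functions to be estimated are
\[
\sum_j(\ell_{j+1}-\ell_j)\,S(\theta-j\omega)\qquad\text{and}\qquad\sum_j\Delta\ell_j\,S(\theta-j\omega).
\]
Replacing $\ell_j$ with $\lambda(j)$ changes these sums by at most $C\sum_{|j|>N_1}\lambda(j)\le CM^{-3}$.

Choose a denominator $q\in[\sqrt M,\kappa\sqrt M]$. The function $S$ has mean zero and variation $2$ on $\T$. By the Denjoy--Koksma inequality \cite{H79}, the sum of $S(\theta-j\omega)$ over $q$ consecutive values of $j$ has absolute value at most $2$. Split $\Z$ into blocks of length $q$, and compare a summable sequence $(w_j)$ on each block with its term of least absolute value. We obtain
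\[
\Bigl|\sum_jw_jS(\theta-j\omega)\Bigr|\le\frac2q\sum_j|w_j|+\frac q2\sum_j|w_{j+1}-w_j| .
\]
For $k=1,2,3$, the $k$-th differences of $\lambda(j)$ have $\ell^1$ norm at most $\int_\R|\lambda^{(k)}|\le CM^{-k}$. Both estimates follow.
\end{proof}

\subsection{The force}

Define the decreasing sequence
\[
\rho_0=\ell_0,\qquad\rho_n=\lambda(2N_n)/6\quad(n\ge1).
\]
By Lemma \ref{porous}$(a)$, for $n\ge1$ and $z\in\tL$,
\begin{equation}\label{walls}
\text{the gaps bounding the $N_n$-cell or the $2N_n$-cell of $z$ have length at least }3\rho_n\xi_n(z).
\end{equation}

\begin{proposition}\label{force}
There is $\varphi_0\in C^\infty(\T)$, equal to $g+g^{-1}-2\,\mathrm{id}$ on $\tL$, such that
\begin{equation}\label{affine}
\bigl|\varphi_0(x)-\varphi_0(z)-V_n(z)(x-z)\bigr|\le\frac{\mathbf 1_{H_n}(z)}{m^2R_n}\,|x-z|
\end{equation}
for $z\in\tL$ and $x\in\R$, in each of the following cases:
\begin{itemize}
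\item[$(i)$] $n=0$;
\item[$(ii)$] $n\ge1$ and $x$ lies in the $N_n$-cell of $z$;
\item[$(iii)$] $n\ge1$ and $|x-z|\le\rho_n\xi_n(z)$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix a smooth non-decreasing function $\chi$ on $[0,1]$, equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$. Let $\chi_j$ and $b_j$ be the compositions of $\chi$ and $\chi'$ with the increasing affine map from $I_j$ onto $(0,1)$. We extend $b_j$ by zero. It is supported in the middle third of $I_j$, and its integral is $\ell_j$.

We extend a locally constant function $U$ on $\Lambda$ to the circle by setting
\[
\widehat U=(1-\chi_j)\,U(j^-)+\chi_j\,U(j^+)\qquad\text{on }I_j .
\]
This extension is linear in $U$. It is smooth, since it varies only on the middle thirds of finitely many gaps.

Apply this to $U_n=V_{n+1}-V_n$. Suppose that $n\ge1$ and $U_n(j^-)\ne U_n(j^+)$. By Proposition \ref{weights}, $|j|\le2AQ_{n+1}\le N_n$, and one of the points $j^\pm$ lies in $H_n\subset H_{n(j)}$. So $j$ is active, and $\ell_j\ge\lambda(N_n)$. For every fixed $r$, it follows that
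\begin{equation}\label{Cr}
\|\widehat U_n\|_{C^r}=O\bigl(R_n^{-1}\lambda(N_{n+1})^{-r}\bigr).
\end{equation}
By \eqref{growth}, the series $W_0=\sum_{n\ge0}\widehat U_n$ converges in $C^\infty$. Since $V_0=0$, we have $W_0=\widehat V_n+\sum_{k\ge n}\widehat U_k$ for every $n$.

Put $e_j=\ell_j^{-1}\bigl(\Delta\ell_j-\int_{I_j}W_0\bigr)$, and let $n=n(j)$. If $j$ is not active, then $W_0=V_n(j)$ on $I_j$, so $e_j=0$ by Lemma \ref{gaps}$(b)$. If $j$ is active, then $\ell_j\ge\lambda(N_{n+1})$, and $|e_j|\le C\mu^2/R_n$ by Lemma \ref{gaps}$(c)$ and Proposition \ref{weights}$(b)$. The functions $b_j$ have disjoint supports, so $\sum_{n(j)=n}e_jb_j$ also satisfies the bound \eqref{Cr}. Hence
\[
W=W_0+\sum_je_jb_j
\]
is smooth, and $\int_{I_j}W=\Delta\ell_j$ for all $j$.

Let $\varphi_0$ be a primitive of $W$ which agrees with $g+g^{-1}-2\,\mathrm{id}$ at one point of $\tL$. Since $\Lambda$ has measure zero, \eqref{sumgaps} shows that they agree on all of $\tL$. In particular $\int_\T W=0$, and $\varphi_0$ is periodic.

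It remains to prove \eqref{affine}. We have $|W|\le C\mu^2\le m^{-2}$, which is case $(i)$. Let $n\ge1$, and let $P$ be the $N_n$-cell of $z$. Let $J$ be the convex hull of $P$ together with the adjacent thirds of its two bounding gaps. By \eqref{walls}, the point $x$ belongs to $J$ in cases $(ii)$ and $(iii)$. On $J$ we have
\[
W-V_n(z)=\sum_{k\ge n}\widehat U_k+\sum_{n(j)\ge n}e_jb_j .
\]
The right-hand side is bounded by $C\mu^2/R_n\le1/(m^2R_n)$. If $z\notin H_n$, then $P$ is disjoint from $H_n$. In that case every $U_k$ with $k\ge n$ vanishes on $P$, and no gap with both ends in $P$ is active. The right-hand side is then zero on $J$. Integration from $z$ to $x$ gives \eqref{affine}.
\end{proof}

\section{Orbits near the Cantor set}\label{SHADOW}

We now add a non-negative force $\psi$, and prove that the only solutions of the new equation which stay close to the dynamics of $g$ are the orbits of $g$.

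Set $s_n=\rho_{n+1}e^{-mL_n}$. By mollifying an indicator function, choose a smooth $\psi_n\colon\T\to[0,1]$ which vanishes on $\Lambda$, equals $1$ where $\dist(\cdot,\Lambda)\ge s_n$, and has $C^r$ norm $O(s_n^{-r})$ for every $r$. By \eqref{growth}, $\log(1/s_n)=O(n\log n)$, and so
\[
\psi=\sum_{n\ge0}\psi_n/R_n
\]
converges in $C^\infty$. This function is non-negative and vanishes on $\Lambda$. Moreover, for every $n$,
\begin{equation}\label{barrier}
R_n\psi(x)<1\quad\Longrightarrow\quad\dist(x,\Lambda)<s_n .
\end{equation}

Put $K_n=3AmQ_n$. By \eqref{returns}, any $K_n$ consecutive steps advance a level $n$ clock by at least $2m$ and at most $Cm$. Since $M$ is large, $N_n\ge3K_n$ for $n\ge1$. We begin with two properties of $g$ on this time scale.

\begin{lemma}\label{distortion}
There is $C_1\ge1$ with the following property. Let $z,z'\in\tL$ satisfy $|z'-z|\le s\,\xi_n(z)$, where $s\le\rho_n$. Then $\xi_n(g^kz')=\xi_n(g^kz)$ for $|k|\le2K_n$. Moreover, the level $n$ profile $u$ of $(g^kz'-g^kz)_{|k|\le2K_n}$ along $z$ satisfies
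\[
|u|\le C_1s,\qquad|u'|\le C_1s/m .
\]
\end{lemma}

\begin{proof}
We may assume $z\ne z'$. If $n\ge1$, then $z$ and $z'$ lie in the same $2N_n$-cell, by \eqref{walls}. Hence $g^kz$ and $g^kz'$ lie in the same $N_n$-cell for $|k|\le3K_n$. This gives the first assertion, which is trivial for $n=0$.

Consider the profile on the larger range $|k|\le3K_n$. It has constant sign, because $g$ is increasing. Both orbits solve $\Delta x_k=\varphi_0(x_k)$. By Lemma \ref{jump} and \eqref{affine}, $|[u']|\le|u|/m^2$ at the integers and $[u']=0$ elsewhere. So Lemma \ref{slopes}$(b)$ applies to $|u|$ at every integer within distance $1$ of $[\sigma_{-2K_n},\sigma_{2K_n}]$. This interval has length at most $Cm$, and therefore $|u|$ varies on it by a factor at most $C$. Since $|u(\sigma_0)|\le s$, both bounds follow.
\end{proof}

The next lemma uses porosity. Its point is that the bound does not depend on the length of the chain.

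\begin{lemma}\label{chains}
Let $C_2=2C_1^2/c_0$ and $0<s\le\rho_n/C_2$. Let $Y_1,\dots,Y_p\in\tL$. Suppose that for each $t<p$ there is $k$, with $|k|\le2K_n$, such that $|g^kY_{t+1}-g^kY_t|\le s\,\xi_n(g^kY_t)$. Then, for all $t$ and all $|k|\le2K_n$,
\[
\xi_n(g^kY_t)=\xi_n(g^kY_1)\qquad\text{and}\qquad|g^kY_t-g^kY_1|\le C_2s\,\xi_n(g^kY_1).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{distortion}, the numbers $\xi_n(Y_t)$ have a common value $\zeta\le1$, and $|Y_{t+1}-Y_t|\le C_1s\zeta$. Apply Lemma \ref{porous}$(b)$ to $Y_1$ at the scale $2C_1s\zeta/c_0\le\rho_n\zeta\le\ell_0$. The resulting cell is bounded by gaps longer than every step of the chain, so it contains the whole chain. Thus $|Y_t-Y_1|\le2C_1s\zeta/c_0$. A second application of Lemma \ref{distortion} concludes the proof.
\end{proof}

\begin{definition}
A real sequence $(x_i)_{i\in\Z}$ is \emph{$(n,\rho)$-shadowed} if, for every $i\in\Z$, there is $z_i\in\tL$ such that
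\[
|x_{i+k}-g^kz_i|\le\rho\,\xi_n(g^kz_i)\qquad\text{for }|k|\le K_n .
\]
\end{definition}

\begin{lemma}\label{extension}
Let $C_3=3C_1$. Suppose that $(x_i)$ is $(n,\rho)$-shadowed, and let $T\ge1$ be an integer with $C_3^T\rho\le\rho_n$. Then
\[
|x_{i+k}-g^kz_i|\le C_3^T\rho\,\xi_n(g^kz_i)\qquad\text{for }|k|\le TK_n .
\]
\end{lemma}

\begin{proof}
The case $T=1$ is clear. Suppose that the bound holds for $T$, and that $C_3^{T+1}\rho\le\rho_n$. Put $E=C_3^T\rho$ and $k=\pm TK_n$. The points $g^kz_i$ and $z_{i+k}$ both approximate $x_{i+k}$, so their distance is at most $2E$ times the larger of their two weights. By Lemma \ref{distortion}, during $K_n$ further steps their iterates have equal weights and stay within $2C_1E\,\xi_n$ of each other. The bound thus extends to $|k|\le(T+1)K_n$, with constant $\rho+2C_1E\le C_3E$.
\end{proof}

In the rest of the section we consider sequences which satisfy
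\begin{equation}\label{inequality}
\Delta x_i\ge\varphi_0(x_i)+\psi(x_i)\qquad\text{for all }i\in\Z .
\end{equation}

\begin{proposition}\label{halving}
Let $C_4=2C_3^3$ and $ms_n\le\rho\le\rho_n/C_4$. If $(x_i)$ satisfies \eqref{inequality} and is $(n,\rho)$-shadowed, then it is $(n,\rho/2)$-shadowed.
\end{proposition}

\begin{proof}
It is enough to treat $i=0$. Write $z=z_0$ and $\rho'=C_3^3\rho\le\rho_n/2$. All visits, clocks and profiles in this proof are of level $n$ and are taken along $z$.

\smallskip
\noindent$(i)$ \emph{The relative velocity is small.} Let $u$ be the profile of $(x_k-g^kz)_{|k|\le3K_n}$. By Lemma \ref{extension}, $|u|\le\rho'$. Lemma \ref{jump}, together with \eqref{affine} and \eqref{inequality}, gives
\begin{equation}\label{semiconvex}
[u'](\sigma_k)\ge R_n\,\xi_n(g^kz)\,\psi(x_k)-\frac{\rho'}{m^2}\,\mathbf 1_{H_n}(g^kz).
\end{equation}
Since $\psi\ge0$, Lemma \ref{slopes}$(a)$ applies. All one-sided slopes of $u$ at points of $[\sigma_{-2K_n},\sigma_{2K_n}]$ therefore have absolute value at most $4\rho'/m$.

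\smallskip
\noindent$(ii)$ \emph{At every visit, the sequence is very close to $\tL$.} Let $k_1<\dots<k_p$ be the visits in $[-2K_n,2K_n]$. The weight is $1$ at these times. By $(i)$ and \eqref{semiconvex},
\[
R_n\psi(x_{k_t})\le9\rho'/m<1 .
\]
By \eqref{barrier}, there are points $Y_t\in\tL$ such that $|x_{k_t}-g^{k_t}Y_t|<s_n\le\rho/m$.

\smallskip
\noindent$(iii)$ \emph{The points $Y_t$ form a chain with small steps.} Fix $t<p$. We have $|g^{k_t}Y_t-g^{k_t}z|\le2\rho'\le\rho_n$. By Lemma \ref{distortion}, the points $g^kY_t$ and $g^kz$ have the same weight for $k_t\le k\le k_{t+1}$. On this range, the profile of $(g^kY_t-g^kz)$ has slope at most $C\rho/m$ in absolute value. By $(i)$, the same is true of the profile of $(x_k-g^kY_t)$. The latter has absolute value at most $\rho/m$ at $k_t$, and the range has clock length $1$. Hence
\begin{equation}\label{piece}
|x_k-g^kY_t|\le\frac{C\rho}m\,\xi_n(g^kY_t)\qquad\text{for }k_t\le k\le k_{t+1}.
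\end{equation}
In particular, $|g^kY_{t+1}-g^kY_t|\le C\rho/m$ at $k=k_{t+1}$, where the weight is $1$.

\smallskip
Since $m$ is large, Lemma \ref{chains} applies with $s=C\rho/m$. By \eqref{returns}, every $k$ with $|k|\le K_n$ lies in one of the ranges $[k_t,k_{t+1}]$. Combining that lemma with \eqref{piece}, we obtain
\[
|x_k-g^kY_1|\le\frac{C\rho}m\,\xi_n(g^kY_1)\le\frac\rho2\,\xi_n(g^kY_1)\qquad\text{for }|k|\le K_n .\qedhere
\]
\end{proof}

\begin{proposition}\label{isolation}
If $(x_i)$ satisfies \eqref{inequality} and is $(0,\rho_0/C_4)$-shadowed, then $x_i\in\tL$ and $x_{i+1}=g(x_i)$ for all $i$.
\end{proposition}

\begin{proof}
Suppose that the sequence is $(n,\rho_n/C_4)$-shadowed. Repeated use of Proposition \ref{halving} shows that it is $(n,ms_n)$-shadowed. Let $T=\lceil L_n\rceil\le2L_n$, so that $K_{n+1}\le TK_n$. Since $m$ is large, for all $n$ we have
\[
e^{D_n}C_3^T\,ms_n\le m\bigl(C_3^2e^{1-m}\bigr)^{L_n}\rho_{n+1}\le\rho_{n+1}/C_4 .
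\]
We can therefore apply Lemma \ref{extension}. As $\xi_n\le e^{D_n}\xi_{n+1}$, the sequence is $(n+1,\rho_{n+1}/C_4)$-shadowed.

By induction, for all $i$ and $n$ there is $z\in\tL$ such that $|x_i-z|\le\rho_n$ and $|x_{i+1}-g(z)|\le\rho_n$. The result follows because $\rho_n\to0$, the set $\tL$ is closed, and $g$ is continuous.
\end{proof}

\section{Twist maps without periodic orbits}\label{MAP}

Let $\varphi=\varphi_0+\psi$. The map $G_\varphi$ preserves a Cantor set over $\Lambda$, but it has fixed points, as noted in the introduction. We modify its generating function at velocities away from $\omega$.

Set $\varepsilon=\ell_0/m=c/(mM)$. Fix a smooth $\beta\colon\R\to[0,1]$ which is $0$ on $[-1,1]$ and $1$ outside $(-2,2)$. Recall that $b_0$ is supported in the middle third of $I_0$ and has integral $\ell_0$. For $\gamma\in(0,1)$, define $B$ and the periodic function $a$ by
\[
B(v)=\varepsilon^2\beta(v/\varepsilon),\qquad a'=\gamma\,(1-b_0/\ell_0),\qquad a(0)=0 .
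\]
Then $|a|\le\gamma$ and $|a'|\le C\gamma/\ell_0$. We fix $\gamma$, independently of $m$ and $M$, so small that
\begin{equation}\label{aB}
|a(x)B'(v)|+|a'(x)B(v)|\le\varepsilon/8,\qquad|a(x)B''(v)|+|a'(x)B'(v)|\le1/2
\end{equation}
for all $x$ and $v$.

We have $s_0\le\lambda(N_1)\le M^{-7}$ and $|\varphi_0'|\le m^{-2}$, and every point of $\T$ is within $\ell_0$ of $\Lambda$. By Lemma \ref{small}, for $M$ large we thus have $\ell_0\le1/4$, $s_0\le\varepsilon$, $|\varphi_0|\le\ell_0/4$, and
\begin{equation}\label{final}
|g-\mathrm{id}-\omega|\le\varepsilon/8\ \text{ on }\tL,\qquad|\varphi_0(x)|\le\gamma\varepsilon^2/2\ \text{ if }\dist(x,\Lambda)<s_0 .
\end{equation}
Since $\psi\ge1$ on the middle third of $I_0$, the number $f_*=\int_\T\varphi$ is at least $\ell_0/3-\ell_0/4>0$.

For $f\in\R$, consider the generating function
\[
h_f(x,x')=\frac{v^2}2+a(x)B(v)+\int_0^x\varphi+fx,\qquad v=x'-x-\omega .
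\]
By \eqref{aB}, $-\partial_{12}h_f=1+aB''-a'B'$ lies in $[\frac12,\frac32]$. So $h_f$ generates a twist map $F_f$, of flux $f_*+f$. The relations \eqref{generating} read
\begin{equation}\label{drift}
y'=v+a(x)B'(v),\qquad y'-y=\varphi(x)+f+a'(x)B(v).
\end{equation}
For an orbit $(x_i,y_i)$ we write $v_i=x_{i+1}-x_i-\omega$. If $|v_i|\le\varepsilon$ for all $i$, these relations reduce to
\begin{equation}\label{reduced}
y_{i+1}=v_i,\qquad\Delta x_i=\varphi(x_i)+f .
\end{equation}

\begin{theorem}\label{main}
Let $\mathcal M$ be the projection to $\T\times\R$ of $\{(z,\,z-g^{-1}z-\omega):z\in\tL\}$.
\begin{itemize}
\item[$(a)$] The set $\mathcal M$ is a minimal Aubry--Mather Cantor set of $F_0$, of rotation number $\omega$.
\item[$(b)$] Every orbit of $F_0$ outside $\mathcal M$, and every orbit of $F_f$ with $f>0$, satisfies
\[
\lim_{i\to+\infty}y_i=+\infty\qquad\text{or}\qquad\lim_{i\to-\infty}y_i=-\infty .
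\]
\end{itemize}
In particular, $F_0$ has bounded orbits and no periodic point.
\end{theorem}

\begin{proof}
By \eqref{final}, the orbits of $g$ have $|v_i|\le\varepsilon/8$. They solve \eqref{reduced} with $f=0$, because $\psi$ vanishes on $\Lambda$. So $\mathcal M$ is invariant, and the projection to $\T$ conjugates $F_0|_{\mathcal M}$ to $\tau$. This proves $(a)$.

For $(b)$, let $f\ge0$, and let $(x_i,y_i)$ be an orbit of $F_f$ for which neither limit holds. We show that $f=0$ and that the orbit lies in $\mathcal M$.

\smallskip
\noindent$(i)$ \emph{The orbit is confined to a thin annulus.} If $\dist(x,\Lambda)\ge s_0$, then $\psi(x)\ge1$, and \eqref{drift} gives $y'-y\ge1/2$. If $\dist(x,\Lambda)<s_0$, then $a'(x)=\gamma$, and so $y'-y\ge\gamma B(v)-\gamma\varepsilon^2/2$. Moreover $|y'-v|\le\varepsilon/8$, by \eqref{aB}. Consequently,
\begin{equation}\label{monotone}
y'-y\ge-\varepsilon^2\ \text{ always},\qquad y'-y\ge\gamma\varepsilon^2/2\ \text{ if }|y'|\ge3\varepsilon .
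\end{equation}
If some $y_i$ is at most $-3\varepsilon$, then \eqref{monotone} forces $y_i\to-\infty$ in the past. If some $y_i$ is at least $4\varepsilon$, it forces $y_i\to+\infty$ in the future. Hence $-3\varepsilon<y_i<4\varepsilon$ for all $i$, and $|v_i|\le5\varepsilon$. As $y_{i+1}-y_i<7\varepsilon<1/2$, we also have $\dist(x_i,\tL)<s_0\le\varepsilon$.

\smallskip
\noindent$(ii)$ \emph{The orbit is shadowed at level $0$.} Choose $z_i\in\tL$ with $|x_i-z_i|\le\varepsilon$. By $(i)$ and \eqref{final}, $|z_{i+1}-g(z_i)|\le8\varepsilon$. Fix $i$, and apply Lemma \ref{chains}, with $n=0$ and $s=8\varepsilon$, to the points $g^{-k}z_{i+k}$, $|k|\le K_0$. We find $|z_{i+k}-g^kz_i|\le16C_2\varepsilon$. So $(x_i)$ is $(0,C\varepsilon)$-shadowed, and $C\varepsilon=C\rho_0/m\le\rho_0/C_4$.

\smallskip
\noindent$(iii)$ \emph{The orbit avoids the modified region.} By $(ii)$ and \eqref{final},
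\[
|v_i+\dots+v_{i+m-1}|=|x_{i+m}-x_i-m\omega|\le2C\varepsilon+m\varepsilon/8\le m\varepsilon/4 .
\]
Among any $m$ consecutive velocities, therefore, one is at most $\varepsilon/4$ and one is at least $-\varepsilon/4$. On the other hand, \eqref{monotone} and $|y_{i+1}-v_i|\le\varepsilon/8$ give
\[
v_{i'}\ge v_i-\varepsilon/4-m\varepsilon^2\ge v_i-\varepsilon/2\qquad\text{for }i\le i'\le i+m .
\]
Comparing $v_i$ with the following and with the preceding $m$ velocities, we conclude that $|v_i|\le3\varepsilon/4$ for all $i$.

\smallskip
By $(iii)$, the orbit satisfies \eqref{reduced}, and hence \eqref{inequality}. By $(ii)$ and Proposition \ref{isolation}, $(x_i)$ is an orbit of $g$. Then $\Delta x_i=\varphi(x_i)$, so $f=0$. Finally $y_i=v_{i-1}$, so the orbit lies in $\mathcal M$.
\end{proof}

The flux can be cancelled inside a single gap, without changing the dynamics near the Cantor set.

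\begin{corollary}\label{exact}
Let $\bar\varphi=\varphi-f_*b_0/\ell_0$. The standard-like map $G_{\bar\varphi}$ is exact. It has a minimal Aubry--Mather Cantor set $\mathcal M'$ of rotation number $\omega$, with a neighbourhood $\mathcal U$ such that
\[
\bigcap_{i\in\Z}G_{\bar\varphi}^i(\mathcal U)=\mathcal M' .
\]
In particular, $\mathcal M'$ is not a Hausdorff limit of periodic orbits.
\end{corollary}

\begin{proof}
The function $\bar\varphi$ has mean zero, so $G_{\bar\varphi}$ is exact. Let $\mathcal M'$ be the projection of $\{(z,z-g^{-1}z):z\in\tL\}$, and let
\[
\mathcal U=\{(x,y):\ \dist(x,\Lambda)<\ell_0/3,\ |y+\varphi(x)-\omega|<\varepsilon\}.
\]
This open set contains $\mathcal M'$, and $\bar\varphi(x)=\varphi(x)$ at its points. Thus $\mathcal M'$ is invariant and carries the dynamics of $g$. An orbit of $G_{\bar\varphi}$ contained in $\mathcal U$ satisfies $|v_i|<\varepsilon$ and $\Delta x_i=\varphi(x_i)$. By \eqref{reduced}, $(x_i,v_{i-1})$ is then a bounded orbit of $F_0$. By Theorem \ref{main}, $(x_i)$ is an orbit of $g$.
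\end{proof}

A \emph{generalized Frenkel--Kontorova chain} is given by a smooth interaction $\mathcal H(x,x')$ with $\mathcal H(x+1,x'+1)=\mathcal H(x,x')$ and $\sup\partial_{12}\mathcal H<0$. Its equilibria under a tilt $e$ are the solutions of
\[
\partial_2\mathcal H(x_{i-1},x_i)+\partial_1\mathcal H(x_i,x_{i+1})+e=0 .
\]
A configuration is \emph{ordered} if its translates $(x_{i+k}+l)_{i\in\Z}$, for $k,l\in\Z$, are pairwise comparable. It then has a mean spacing $\alpha$, and $|x_i-x_0-i\alpha|\le1$ for all $i$; see \cite{Ban}. The \emph{depinning force} $\mathcal F(\alpha)$ is the supremum of the tilts $e$ which admit an ordered equilibrium of mean spacing $\alpha$. Up to the direction of the tilt, this is the quantity studied in \cite{FM,QW}.

\begin{corollary}\label{FK}
For the chain $\mathcal H=h_{-f_*}$, one has $\mathcal F(\omega)=f_*$ and $\mathcal F(\alpha)<f_*$ for every real $\alpha\ne\omega$.
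\end{corollary}

\begin{proof}
The ordered configurations of mean spacing $\alpha$ with $x_0\in[0,1]$ form a compact set for pointwise convergence. So the set of admissible tilts is compact, and it contains $0$ by Aubry--Mather theory. Hence the supremum is attained.

An ordered equilibrium under the tilt $e$ gives a bounded orbit of $F_{e-f_*}$. If $e\ge f_*$, Theorem \ref{main} implies that $e=f_*$ and $\alpha=\omega$. Conversely, the orbits of $g$ are ordered equilibria under the tilt $f_*$.
\end{proof}

\begin{remark}
The proof uses smooth cut-off functions. It also uses the constant type condition, notably in \eqref{returns} and in Lemma \ref{porous}. It therefore leaves open the Question for real-analytic twist maps, and the existence of such Cantor sets for other rotation numbers. Nor does it produce a compact aperiodic energy level of a Hamiltonian convex in the momenta. The usual passage from a trap to a plug adds a mirror copy of the trap, and this reverses the sign of the twist.
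\end{remark}

\end{document}
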